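\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\loc}{\textnormal{loc}}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of finite point blowup for critical gKdV]
{A short proof of finite point blowup for the critical generalized
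Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martel and Pilod proved that the mass critical generalized Korteweg-de~Vries
equation has $H^1$ solutions which concentrate a soliton at a finite point, with a
gradient of size $(T-t)^{-2/5}$. Their argument starts from the singularity and
requires an approximate solution of order five, followed by a passage to the limit.
In this article, we give a short proof which runs forward in time. We place a narrow
soliton on a small negative bump and we follow the solution by means of the
conservation laws and their localized versions. No approximate solution is
constructed and no compactness is used. The proof also shows that this blowup is
stable: it occurs for an open set of initial data in $H^1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
This article concerns singularity formation for the mass critical generalized
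Korteweg-de Vries equation (gKdV)
\begin{equation}\label{gkdv}
\partial_t u+\partial_x\big(\partial_x^2u+u^5\big)=0,\quad (t,x)\in[0,T)\times\RR .
\end{equation}
We use the local theory of Kenig, Ponce and Vega~\cite{KPV} in the following form.
Each $u_0\in H^1(\RR)$ generates a maximal solution $u\in\cC([0,T),H^1(\RR))$, which
depends continuously on $u_0$ on compact time intervals and keeps any higher Sobolev
regularity of $u_0$. If $T<\infty$, then $\|\partial_xu(t)\|_{L^2}\to\infty$ as
$t\uparrow T$. The quantities
\[
\int u^2\quad\mbox{and}\quad E(u)=\frac12\int(\partial_xu)^2-\frac16\int u^6
\]
do not depend on time. The equation is invariant under translations and under the
scaling $u\mapsto k^{1/2}u(k^3t,kx)$, $k>0$, which preserves the $L^2$ norm.
The ground state
\[
Q(x)=\big(3\sech^2(2x)\big)^{1/4}
\]
satisfies $Q''+Q^5=Q$ and $E(Q)=0$, and it gives the soliton $Q(x-t)$. By Weinstein's
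inequality~\cite{We83}, blowup requires $\|u_0\|_{L^2}\geq\|Q\|_{L^2}$.

\subsection{Blowup with a soliton escaping to infinity}
Near this threshold, blowup was established by Merle~\cite{Me} and by Martel and
Merle~\cite{MMannals,MMjams}, on the basis of the rigidity theorem of~\cite{MMjmpa}.
For data close to $Q$ with a small weighted norm on the right, Martel, Merle and
Rapha\"el~\cite{MMR1} showed that solutions which blow up near the soliton do so
with $\|\partial_xu(t)\|_{L^2}\sim C(T-t)^{-1}$. A slowly decaying tail in front of
the soliton produces the other rates $(T-t)^{-\nu}$, $\nu>\frac12$;
see~\cite{MMR3} and Manatova~\cite{Ma}. Since a soliton of width $\lambda$ has speed
$\lambda^{-2}$, in all these regimes it travels an infinite distance before time $T$.

\subsection{Blowup at a finite point}
The first solution concentrating at a finite point, with $\nu=\frac25$, was found by
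Martel and Pilod~\cite{MP1}. The same authors then obtained the range
$\nu\in(\frac37,\frac12)$ in~\cite{MP2}. Both constructions start from the blow-up
time. They combine a high order approximate solution, a third modulation parameter,
a virial-energy functional and a weak limit of solutions. This scheme gives no
information on stability, a question raised in~\cite{MP2}.

\subsection{Main result}
Our purpose is to give a simpler proof of the main theorem of~\cite{MP1}.

\begin{theorem}[Martel and Pilod]\label{th:1}
Let $\delta>0$. Equation~\eqref{gkdv} has a solution $u\in\cC([0,T),H^1(\RR))$, with
$0<T<\infty$, which can be written
\[
u(t,x)=\frac1{(T-t)^{\frac15}}Q\left(\frac{x-\sigma(t)}{(T-t)^{\frac25}}\right)+r(t,x),
\]
where
\[
\lim_{t\uparrow T}\sigma(t)=0,\qquad
\sup_{t\in[0,T)}\|r(t)\|_{L^2}\leq\delta,\qquad
\lim_{t\uparrow T}\,(T-t)^{\frac25}\|\partial_xr(t)\|_{L^2}=0 .
\]
Consequently, $(T-t)^{\frac25}\|\partial_xu(t)\|_{L^2}\to\|Q'\|_{L^2}$ as
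$t\uparrow T$.
\end{theorem}

At no additional cost, the argument gives the following stronger statement, which to
our knowledge is new.

\begin{theorem}\label{th:2}
Let $\delta>0$. The ball of center $Q$ and radius $\delta$ in $H^1(\RR)$ contains a
nonempty open set $\cO$ such that for every $u_0\in\cO$, the solution of~\eqref{gkdv}
blows up at a finite time $T$ and satisfies on $[0,T)$
\begin{equation}\label{decomp}
u(t,x)=\frac1{\lambda^{\frac12}(t)}(Q+\e)\left(t,\frac{x-\sigma(t)}{\lambda(t)}\right),
\end{equation}
with $\sup_{[0,T)}\|\e(t)\|_{L^2}\leq\delta$. Moreover, there are $\ell>0$ and
$x_\star\in\RR$, depending on $u_0$, such that as $t\uparrow T$,
\[
\|\partial_y\e(t)\|_{L^2}\to0,\qquad \lambda(t)\sim\ell\,(T-t)^{\frac25},\qquad
x_\star-\sigma(t)\sim5\ell^{-2}(T-t)^{\frac15}.
\]
\end{theorem}

\begin{remark}
By density, $\cO$ contains smooth, compactly supported functions. This is compatible
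with~\cite{MMR1}, since their weighted norm is large. We do not recover the sharp
error terms of~\cite[Section~6]{MP1}, which are not part of Theorem~\ref{th:1}, and
we say nothing about the solutions of~\cite{MP2}.
\end{remark}

\subsection{Sketch of the proof}
We write the solution as in~\eqref{decomp}, with the rescaled time $s$ given by
$ds=\lambda^{-3}dt$. Let $\kappa=\frac12\int Q$ and $p=\int\e Q$. There are three
steps.

\smallskip
\noindent\emph{The background.} Let $a(s)$ be an average of $u$ slightly ahead of the
soliton. The energy located on the right of the soliton stays bounded, and this
forces $a$ to converge. For our initial data, $a$ stays close to $-\kappa$.

\smallskip
\noindent\emph{The blow-up law.} Testing the equation against a primitive of
$\frac12Q+yQ'$ gives, up to the derivative of a small quantity,
\[
(\lambda^{\frac12})_s\approx\frac a\kappa\,\lambda,
\]
provided that $p$ and the terms quadratic in $\e$ are $o(s^{-1})$. For $a=-\kappa$,
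this means $\lambda\approx s^{-2}$ and $T-t\approx\frac15s^{-5}$, which is the rate
$\frac25$.

\smallskip
\noindent\emph{The remainder.} We consider the localized mass
\[
\cF=2p+\int\left(\e-\frac Ys\right)^2\varphi,\qquad Y(y)=\int_0^y(Q+2zQ'(z))\,dz,
\]
where $\varphi$ is a slowly varying weight. By the conservation of energy, $2p$ is
close to $\int(\e_y^2-5Q^4\e^2)$, so that $\cF$ controls $\e$ in $\dot H^1$ and
locally in $L^2$. On the other hand, a computation at the $L^2$ level shows that
\[
\cF_s+\frac4s\,\cF\leq Cs^{-2-\frac18}.
\]
Thus $\cF\leq Cs^{-1-\frac18}$, which is all that the second step requires.

\smallskip

The gain comes from the direction of time. The mode $s^{-4}\approx\lambda^2$ allowed
by the last inequality decays towards the singularity. When one starts from the
singularity, the same mode amplifies the errors, and a very precise approximate
solution is needed to compensate.

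Several ideas are borrowed. The link between the rate $\frac25$ and a locally constant
background is due to~\cite{MP1}, as is the role of an odd correction: $Y$ is a
multiple of the image by the linearized operator of the first corrector
of~\cite{MP1}. The forward study of a soliton driven by a background, with the formal
law above, appears in~\cite{MMR3}. The orthogonality conditions, the test function of
the second step and the use of the energy to control $p$ come from the work of Martel
and Merle~\cite{MMjmpa,MMannals,MMjams}. The weighted identities go back to
Kato~\cite{Kato}, and a single weight carries both the monotonicity and the virial
estimate as in~\cite{MMR1}. What we add is the functional $\cF$ and the treatment of
the background as an unknown. Apart from the local theory, the only result used
without proof is Lemma~\ref{le:coer}, which gathers two classical inequalities also
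used in~\cite{MP1}.

\subsection{Notation}
Subscripts $t,x,s,y$ denote partial derivatives and $(\cdot,\cdot)$ is the scalar
product of $L^2(\RR)$. We set
\[
\Lambda v=\frac v2+yv_y,\qquad \cL v=-v_{yy}+v-5Q^4v,\qquad
\|v\|_\loc^2=\int v^2e^{-\frac{|y|}2}.
\]
The operator $\Lambda$ is skew-symmetric, and direct computations give
\begin{equation}\label{alg}
(Q,\Lambda Q)=0,\qquad \cL\Lambda Q=-2Q,\qquad \int\Lambda Q=-\kappa .
\end{equation}
Hence the function $Y=2\int_0^y\Lambda Q$ is odd and $|Y+\kappa|\lesssim e^{-y/2}$
for $y>0$. Constants denoted by $C$, or implicit in $\lesssim$ and $O(\cdot)$, may
depend on the number $\alpha$ and the function $f$ fixed in Section~\ref{S:data}, but
never on $s$ or on the initial rescaled time $s_0$. We take $s_0$ large enough
whenever this is needed.

\section{Modulation close to the soliton}

\subsection{Two quadratic forms}
Let
\[
\cH(v)=\int\big(3v_y^2+v^2-5Q^4v^2+20yQ^3Q'v^2\big).
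\]

\begin{lemma}\label{le:coer}
There is $\mu\in(0,1)$ such that for all $v\in H^1(\RR)$,
\[
\min\big\{(\cL v,v),\,\cH(v)\big\}\geq\mu\|v\|_{H^1}^2
-\frac1\mu\big[(v,Q)^2+(v,\Lambda Q)^2+(v,y\Lambda Q)^2\big].
\]
\end{lemma}

For $\cL$, this follows from~\cite{We85} and is stated in~\cite[Lemma~2.1]{MMR1}.
For $\cH$, the coercivity when the three scalar products vanish is due to Martel and
Merle~\cite[Proposition~4]{MMjmpa} (see also~\cite[Lemma~3.4]{MMR1}), and the general
case follows by projection.

\subsection{Decomposition of the solution}\label{S:mod}
In~\eqref{decomp}, we impose
\begin{equation}\label{ortho}
(\e,\Lambda Q)=(\e,y\Lambda Q)=0 .
\end{equation}
With respect to variations of $\log\lambda$ and of $\sigma$ (the latter measured in
units of $\lambda$), the Jacobian matrix of these two conditions is
$\|\Lambda Q\|_{L^2}^2\,\mathrm{Id}+O(\|\e\|_{L^2})$. By the implicit function theorem,
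there is $\alpha_0>0$ such that a decomposition satisfying~\eqref{ortho} and
$\|\e\|_{H^1}<3\alpha_0$ extends continuously to nearby functions. Along a solution,
$\lambda$ and $\sigma$ are of class $\cC^1$. We choose $\alpha_0\leq\frac14$ with
$12\alpha_0^4\leq\mu$. Set
\begin{gather*}
s=s_0+\int_0^t\frac{dt'}{\lambda^3(t')},\qquad \beta=\frac{\lambda_s}\lambda,\qquad
\gamma=\frac{\sigma_s}\lambda-1,\qquad w=Q+\e,\qquad p=(\e,Q),\\
F=w^5-Q^5,\qquad K=\frac16\big(w^6-Q^6-6Q^5\e\big).
\end{gather*}
Then~\eqref{gkdv} becomes
\begin{equation}\label{eq:w}
w_s=\e_s=\partial_y\big(\e-\e_{yy}-F\big)+\beta\Lambda w+\gamma w_y,
\qquad \e-\e_{yy}-F=w-w_{yy}-w^5 .
\end{equation}
Differentiating~\eqref{ortho} and inverting the same matrix, we find
\begin{equation}\label{mod}
|\beta|+|\gamma|\lesssim\|\e\|_\loc .
\end{equation}
The two conservation laws read
\begin{equation}\label{cons}
\|\e\|_{L^2}^2+2p=\|u_0\|_{L^2}^2-\|Q\|_{L^2}^2,\qquad
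2p=\int\e_y^2-2\int K-2\lambda^2E(u_0).
\end{equation}

\begin{remark}
We compute as if $u$ were smooth, which would be enough for Theorem~\ref{th:1}. Apart
from linear functionals of $u$, we only differentiate a weighted mass and a weighted
energy, and in the second case we discard the nonpositive terms containing $u_{xx}$.
The resulting relations involve only $H^1$ quantities. In integrated form, they
extend to $H^1$ solutions by approximating $u_0$, the weight being kept fixed.
\end{remark}

\section{Bootstrap setting}

\subsection{The weights}
Let $\chi$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$. We define
\[
R=s^{\frac18},\qquad \chi_R=\chi\Big(\frac yR\Big),\qquad g=-\partial_y\chi_R,\qquad
\varphi=e^{\frac yR}\chi_R^2,\qquad \psi=\Big(1+e^{\frac{R-2y}4}\Big)^{-1},
\]
and $R_0=s_0^{1/8}$. Terms which are exponentially small in $R$ are written
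$O(s^{-10})$. The function $g$ is a probability density supported in $[R,2R]$. The
function $\psi$ is increasing in $y$, and
\begin{equation}\label{psi}
\begin{gathered}
\psi_y\leq\psi,\qquad |\psi_{yyy}|\leq\tfrac14\psi_y,\qquad
\psi\geq\tfrac12\ \mbox{ for } y\geq R,\\
\psi\lesssim s^{-10}\ \mbox{ for } y\leq\tfrac R4,\qquad
(1+|y|)\psi_y\lesssim s^{-10}\ \mbox{ for } y\notin[\tfrac R4,R].
\end{gathered}
\end{equation}
We will follow the quantities
\[
\cN=\int\e_y^2+\int\e^2\varphi,\qquad X=\frac1{\lambda^2}\int w_y^2\psi,\qquad
a=\frac1{\lambda^{\frac12}}\int wg .
\]
In the original variables, $a$ is an average of $u$ over
$[\sigma+\lambda R,\sigma+2\lambda R]$.

\subsection{Choice of the initial data}\label{S:data}
Fix $\alpha\in(0,\alpha_0)$ and $f\in\cC_c^\infty(\RR)$ such that
\[
f(0)=-\kappa,\qquad \|f\|_{L^2}<\alpha .
\]
Let $f_0(y)=s_0^{-1}f(s_0^{-2}y)$, let $\e_\star$ be the projection of $f_0$ on the
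orthogonal complement of $\{Q,\Lambda Q,y\Lambda Q\}$ in $L^2$, and let
\[
u_\star(x)=s_0(Q+\e_\star)(s_0^2x).
\]
Up to a small correction, $u_\star$ is the sum of $f$ and a soliton of width
$s_0^{-2}$. We have $\|f_0\|_{L^2}<\alpha$, $\|f_0\|_{L^\infty}\lesssim s_0^{-1}$ and
$\|f_0'\|_{L^2}\lesssim s_0^{-2}$. Moreover, $\e_\star-f_0$ is a combination of $Q$,
$\Lambda Q$ and $y\Lambda Q$ with coefficients $O(s_0^{-1})$. For $u_0=u_\star$, we
have $\lambda=s_0^{-2}$ and $p=0$ at $s=s_0$, and these bounds give
\begin{equation}\label{init}
\begin{gathered}
\|\e\|_{L^2}<\alpha,\qquad \cN+|p|\lesssim s_0^{-2}R_0,\qquad X\lesssim1,\\
|s_0^2\lambda-1|+|a+\kappa|\lesssim R_0^{-1},\qquad |E(u_0)|\lesssim s_0^2
\end{gathered}
\qquad\mbox{at $s=s_0$,}
\end{equation}
where the bound on $E(u_0)$ follows from~\eqref{cons}. By continuity, \eqref{init}
holds for all $u_0$ in an open ball $\cO_\star$ of $H^1$ centered at $u_\star$, whose
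radius depends on $s_0$. From now on, $u_0\in\cO_\star$.

\subsection{Bootstrap estimates}
Let $\cI=[s_0,s^\star)$ be the largest interval on which the solution and its
decomposition exist and satisfy
\begin{equation}\label{BS}
\frac12\leq s^2\lambda\leq2,\qquad \cN\leq s^{-1}R^{-\frac12}.
\end{equation}
By~\eqref{init}, $s^\star>s_0$.

\begin{proposition}\label{pr:BS}
If $s_0$ is large enough, then $s^\star=\infty$ for all $u_0\in\cO_\star$.
\end{proposition}

The proof ends in Section~\ref{S:close}. Until then, all estimates are stated for
$s\in\cI$.

\subsection{Consequences of the conservation laws}

\begin{lemma}\label{le:cons}
We have
\begin{gather}
\|\e\|_{L^2}\leq2\alpha,\qquad \|\e\|_{L^\infty}\lesssim R^{-2},\qquad
|\beta|+|\gamma|\lesssim\|\e\|_\loc\lesssim\cN^{\frac12}\leq R^{-4},\label{rough}\\
\left|2p-\int\big(\e_y^2-5Q^4\e^2\big)\right|\leq6\alpha^4\cN+Cs^{-2},\qquad
|p|\lesssim s^{-1}R^{-\frac12}.\label{p}
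\end{gather}
\end{lemma}

\begin{proof}
Since $\e^2(y)\lesssim\int_0^1\e^2+(1+|y|)\int\e_y^2$, we have
$\|\e\|_\loc^2\lesssim\cN$. In particular $|p|\lesssim s^{-1/2}$, and the conservation
of mass gives $\|\e\|_{L^2}\leq2\alpha$. The rest of~\eqref{rough} follows from
$\|\e\|_{L^\infty}^2\leq\|\e\|_{L^2}\|\e_y\|_{L^2}$ and~\eqref{mod}. Next,
\[
\big|2K-5Q^4\e^2\big|\leq C\|\e\|_{L^\infty}Q\e^2+\frac13\e^6,\qquad
\int\e^6\leq\|\e\|_{L^2}^4\|\e_y\|_{L^2}^2\leq16\alpha^4\cN,
\]
and $\lambda^2|E(u_0)|\lesssim s^{-4}s_0^2\leq s^{-2}$. Thus \eqref{p} follows
from~\eqref{cons} and~\eqref{BS}.
\end{proof}

\subsection{Control of the background}

\begin{lemma}\label{le:back}
We have
\begin{gather}
|a_s|\lesssim s^{-1}R^{-\frac12},\qquad |a+\kappa|\lesssim R_0^{-\frac12},\label{a}\\
\|w_y\|_{L^2(R,2R)}\lesssim s^{-2},\qquad
\|w-\lambda^{\frac12}a\|_{L^\infty(R,2R)}\lesssim s^{-2}R^{\frac12}.\label{ahead}
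\end{gather}
\end{lemma}

\begin{proof}
We first prove that $X\lesssim1$, using the localized energy
\[
\cE=\frac1{\lambda^2}\int\Big(w_y^2-\frac13w^6\Big)\psi .
\]
For $y\geq R/4$, we have $\|w\|_{L^2(y,\infty)}\leq3\alpha$. Since
$w^2(y)\leq2\int_y^\infty|ww_y|$ and $\psi$ is increasing,
\begin{equation}\label{sup}
w^4(y)\psi(y)\leq36\alpha^2\lambda^2X\quad\mbox{for $y\geq R/4$}.
\end{equation}
Hence $\int w^6\psi\leq324\alpha^4\lambda^2X+O(s^{-10})$, and since
$\alpha\leq\frac14$,
\begin{equation}\label{EX}
\cE\leq X\leq2\cE+Cs^{-6}.
\end{equation}
For a weight $\Psi(t,x)$, integration by parts in~\eqref{gkdv} gives
\begin{align*}
\frac d{dt}\int\Big(u_x^2-\frac13u^6\Big)\Psi
&=\int\Big(u_x^2-\frac13u^6\Big)\Psi_t+\int u_x^2\Psi_{xxx}\\
&\quad-\int\big[(u_{xx}+u^5)^2+2u_{xx}^2-10u^4u_x^2\big]\Psi_x .
\end{align*}
We take $\Psi=\psi(s,(x-\sigma)/\lambda)$, so that $\lambda^3\Psi_t=-V\psi_y$ with
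$V=1+\gamma+\beta y+\frac12R_s$. By~\eqref{psi},
\[
\lambda^2\cE_s\leq\int\left[\Big(\frac14+10w^4-V\Big)w_y^2+\frac13Vw^6\right]\psi_y .
\]
The region $y\notin[\frac R4,R]$ contributes $O(s^{-10})$, because
$\|w\|_{H^1}\lesssim1$. On $[\frac R4,R]$, \eqref{rough} gives
$|w|+|V-1|\lesssim R^{-2}$, so the coefficient of $w_y^2$ is negative. Moreover,
$\int_{R/4}^Rw^2\lesssim s^{-1}R^{-1/2}$ by~\eqref{BS}. Using $\psi_y\leq\psi$
and~\eqref{sup}, we obtain
\[
\cE_s\leq Cs^{-1}R^{-\frac12}X+Cs^{-6}.
\]
As $s^{-1}R^{-1/2}=s^{-17/16}$ is integrable, \eqref{init}, \eqref{EX} and Gronwall's
lemma yield $X\lesssim1$.

This gives the first bound in~\eqref{ahead}. The second one follows, since
$\lambda^{1/2}a$ is an average of $w$ over $[R,2R]$. Finally, by~\eqref{eq:w} and
$g_s=-\frac1{8s}\partial_y(yg)$,
\[
\lambda^{\frac12}a_s
=\int w_y\left[\Big(1+\gamma+\beta y+\frac y{8s}-5w^4\Big)g-g_{yy}\right].
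\]
The bracket is $O(R^{-1})$ and supported in $[R,2R]$. Therefore
$\lambda^{1/2}|a_s|\lesssim s^{-2}R^{-1/2}$, which is the first bound in~\eqref{a}.
The second one follows by integration from~\eqref{init}.
\end{proof}

\subsection{Closing the estimate on the scaling parameter}
Let
\[
\eta=\e-\frac Ys .
\]

\begin{lemma}\label{le:law}
We have
\begin{equation}\label{law}
\left|\frac1{s\lambda^{\frac12}}+\frac a\kappa\right|\lesssim R^{-\frac12}.
\end{equation}
In particular,
\begin{equation}\label{flux}
|s^2\lambda-1|\lesssim R_0^{-\frac12}\quad\mbox{and}\quad
\int_R^{2R}\big(\eta_y^2+\eta^2\big)\lesssim s^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho=\int_{-\infty}^y\Lambda Q=\frac12(Y-\kappa)$, $h=\rho\chi_R$ and $I=(w,h)$.
Since $Y$ is odd, $(Q,\rho)=-\kappa^2$. Since $\|h\|_{L^1}\lesssim R$ and
$\|\e\|_{L^\infty}\lesssim R^{-2}$, we have $I=-\kappa^2+O(R^{-1})$.
By~\eqref{eq:w},
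\begin{equation}\label{I}
I_s+\frac\beta2I=\int\big[w_{yy}-w+w^5-(\gamma+\beta y)w\big]h_y+\int wh_s .
\end{equation}
Here $h_s=\frac y{8s}\rho g$ and $h_y=\Lambda Q+\kappa g+\tilde h$, where $\tilde h$
is supported in $[R,\infty)$ and is $O(e^{-y/2})$ together with its derivatives. The
contribution of $\tilde h$ to~\eqref{I} is $O(s^{-10})$.

By~\eqref{alg} and~\eqref{ortho}, $(w,\Lambda Q)=(w,y\Lambda Q)=0$. Since
$w_{yy}-w+w^5=-\cL\e+O(\e^2)$, the contribution of $\Lambda Q$ is
\[
-(\e,\cL\Lambda Q)+O(\|\e\|_\loc^2)=2p+O(\cN)=O(s^{-1}R^{-\frac12}).
\]
On $[R,2R]$, Lemmas~\ref{le:cons} and~\ref{le:back} give $|w|\lesssim s^{-1}$ and
$|\gamma+\beta y|\lesssim R^{-3}$, and also $|\int w_yg_y|\lesssim s^{-2}$. So the
contribution of $\kappa g$ and $h_s$ is $-\kappa\lambda^{1/2}a+O(s^{-1}R^{-3})$.

It follows that $m=-\kappa^{-2}\lambda^{1/2}I$ satisfies
\[
m=\lambda^{\frac12}\big(1+O(R^{-1})\big),\qquad
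m_s=\lambda\Big(\frac a\kappa+O(R^{-\frac12})\Big).
\]
Using~\eqref{a}, we deduce
\[
\frac d{ds}\Big(\frac1m+\frac{sa}\kappa\Big)=O(R^{-\frac12}).
\]
By~\eqref{init}, the quantity in parentheses is $O(s_0R_0^{-1})$ at $s_0$. Thus it is
$O(sR^{-1/2})$ on $\cI$, which proves~\eqref{law}.

The first bound in~\eqref{flux} follows from~\eqref{law} and~\eqref{a}. Moreover,
\eqref{law} gives $\lambda^{1/2}a=-\kappa s^{-1}+O(s^{-1}R^{-1/2})$. Since
$\eta=w-Q-Y/s$ and $Y(+\infty)=-\kappa$, \eqref{ahead} shows that
$|\eta|\lesssim s^{-1}R^{-1/2}$ on $[R,2R]$ and that
$\|\eta_y\|_{L^2(R,2R)}\lesssim s^{-2}$.
\end{proof}

\section{Mass estimates}

It remains to improve the bound on $\cN$. For this, we use the functional
\[
\cF=2p+\int\eta^2\varphi .
\]
Note that $p=(\eta,Q)$ by parity.

\subsection{Virial-mass estimates}

\begin{proposition}\label{pr:F}
The following hold on $\cI$.
\begin{enumerate}
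\item \emph{Decay of $\cF$.}
\begin{equation}\label{dF}
\cF_s+\frac4s\,\cF\leq Cs^{-2}R^{-1}.
\end{equation}
\item \emph{Lower bound on $\cF$.}
\begin{equation}\label{lowF}
\cF\geq\frac\mu2\,\cN-Cs^{-1}R^{-1}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Computation of $\cF_s$.} We insert~\eqref{eq:w} into
\[
\cF_s=2\int\e_s(Q+\varphi\eta)+\int\eta^2\varphi_s+\frac2{s^2}\int Y\varphi\eta .
\]
By~\eqref{alg}, $Y'-Y'''=-4Q+10Q^4\Lambda Q$. Writing $\e=\eta+Y/s$ in the term
containing $\varphi$, we get
\begin{align*}
2\int\partial_y(\e-\e_{yy})(Q+\varphi\eta)
&=-10\int Q^4Q'\e-\int\big(3\eta_y^2+\eta^2\big)\varphi_y+\int\eta^2\varphi_{yyy}\\
&\quad+\frac4s\int\big(5Q^4\Lambda Q-2Q\big)\varphi\eta .
\end{align*}
Next, writing $\eta=\e-Y/s$ and using $K_y=F\e_y+Q'(F-5Q^4\e)$,
\begin{align*}
-2\int F_y(Q+\varphi\eta)
&=2\int FQ'+2\int(F\e-K)\varphi_y-2\int\varphi Q'(F-5Q^4\e)\\
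&\quad-\frac4s\int F\varphi\Lambda Q-\frac2s\int FY\varphi_y .
\end{align*}
For the modulation terms, we write $w=Q+\eta+Y/s$ and we use the skew-symmetry of
$\beta\Lambda+\gamma\partial_y$, together with $(\Lambda Y,Q)=(Y',Q)=0$. Finally,
$\varphi_s=-\frac y{8s}\varphi_y$. Altogether, $\cF_s=G_1+G_2+G_3+G_4$, where
\begin{align*}
G_1&=-\int\big(3\eta_y^2+\eta^2\big)\varphi_y+\int\eta^2\varphi_{yyy}
+2\int(F\e-K)\varphi_y+2\int(1-\varphi)Q'(F-5Q^4\e),\\
G_2&=-\frac8s\int Q\varphi\eta+\frac4s\int\big(5Q^4\eta-F\big)\varphi\Lambda Q
-\frac2s\int FY\varphi_y,\\
G_3&=2\int(\varphi-1)(\beta\Lambda Q+\gamma Q')\eta,\\
G_4&=-\int\Big(\gamma+\beta y+\frac y{8s}\Big)\varphi_y\eta^2
+\frac2s\int\Big(\beta\Lambda Y+\gamma Y'+\frac Ys\Big)\varphi\eta .
\end{align*}

\smallskip
\noindent\emph{Preliminary bounds.} Set
\[
\cD=\int_{y<2R}\big(\eta_y^2+\eta^2\big)e^{\frac yR},\qquad
\cR=R^{-2}\cD+R^{-1}s^{-1}\cD^{\frac12}+R^{-1}s^{-2}.
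\]
From the definition of $\varphi$, for $k\leq3$,
\begin{equation}\label{phi}
\begin{gathered}
|\partial_y^k\varphi|\lesssim R^{-k}e^{\frac yR}\ONE_{y<2R},\qquad
|\partial_y\sqrt\varphi|\lesssim R^{-1}e^{\frac y{2R}}\ONE_{y<2R},\\
|\varphi-1|+|\sqrt\varphi-1|\lesssim\frac{|y|}R,\qquad
\Big|\varphi-1-\frac yR\Big|\lesssim\frac{y^2}{R^2}.
\end{gathered}
\end{equation}
Since $Y$ and $\eta$ are bounded, and by~\eqref{mod},
\begin{equation}\label{D}
|\beta|+|\gamma|+\|\e\|_\loc+\|\eta\|_\loc\lesssim\cD^{\frac12}+s^{-1},\qquad
\int_{y<2R}\e^2e^{\frac yR}\lesssim\cD+Rs^{-2}.
\end{equation}
By~\eqref{ortho} and~\eqref{p},
\begin{equation}\label{almost}
|(\eta,Q)|+|(\eta,\Lambda Q)|+|(\eta,y\Lambda Q)|\lesssim s^{-1}.
\end{equation}

\smallskip
\noindent\emph{Estimate for $G_1$.} We have $\int\eta^2\varphi_{yyy}=O(R^{-3}\cD)$ and
\[
F\e-K=\frac52Q^4\e^2+O(|\e|^3),\qquad F-5Q^4\e=10Q^3\e^2+O(|\e|^3).
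\]
By~\eqref{rough}, \eqref{phi} and~\eqref{D}, the cubic remainders contribute
$O(R^{-3}(\cD+Rs^{-2}))$. In the quadratic terms, we make three replacements.
\begin{itemize}
\item We replace $\e$ by $\eta$ in the terms containing $Q$. The error is
$O(R^{-1}s^{-1}(\|\eta\|_\loc+s^{-1}))$.
\item We replace $1-\varphi$ by $-y\varphi/R$. The error is
$O(R^{-2}\|\eta\|_\loc^2)$.
\item We replace $\varphi_y$ by $\varphi/R$. These two functions differ only on
$[R,2R]$, so the error is $O(R^{-1}s^{-2})$ by~\eqref{flux}.
\end{itemize}
Thus,
\[
G_1=-\frac1R\int\big(3\eta_y^2+\eta^2-5Q^4\eta^2+20yQ^3Q'\eta^2\big)\varphi+O(\cR).
\]
Let $z=\sqrt\varphi\,\eta\in H^1$. By~\eqref{phi},
$\|z_y-\sqrt\varphi\,\eta_y\|_{L^2}\lesssim R^{-1}\cD^{1/2}$. Hence the last integral
is $\cH(z)+O(R^{-1}\cD)$, and $\|z\|_{H^1}^2\geq\frac12\cD-Cs^{-2}$ by~\eqref{flux}.
By~\eqref{phi}--\eqref{almost}, the scalar products of $z$ with $Q$, $\Lambda Q$ and
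$y\Lambda Q$ are $O(s^{-1}+R^{-1}\cD^{1/2})$. Lemma~\ref{le:coer} gives
\[
G_1\leq-\frac\mu{2R}\cD+C\cR .
\]

\smallskip
\noindent\emph{Estimate for $G_2$.} The first term is
$-\frac8sp+O(s^{-1}R^{-1}\|\eta\|_\loc)$. In the second one,
$5Q^4\eta-F=-\frac5sQ^4Y+O(\e^2)$. The function $Q^4Y\Lambda Q$ is odd, so its integral
against $\varphi$ is $O(R^{-1})$, and this term is
$O(s^{-2}R^{-1}+s^{-1}\|\e\|_\loc^2)$. Since $|F|\lesssim Q^4|\e|+\e^2$, the third
term is $O(s^{-1}R^{-1}(\|\e\|_\loc+\cD+Rs^{-2}))$. By~\eqref{D},
\[
G_2=-\frac8s\,p+O(\cR).
\]

\smallskip
\noindent\emph{Estimate for $G_3$.} By~\eqref{phi},
\[
G_3=\frac2R\big[\beta(\eta,y\Lambda Q)+\gamma(\eta,yQ')\big]
+O\big(R^{-2}(|\beta|+|\gamma|)\|\eta\|_\loc\big).
\]
As $yQ'=\Lambda Q-\frac12Q$, \eqref{D} and~\eqref{almost} give $G_3=O(\cR)$.

\smallskip
\noindent\emph{Estimate for $G_4$.} Here we use $|\beta|+|\gamma|+s^{-1}\lesssim R^{-4}$.
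In the first integral, the region $y<-R^2$ contributes $O(s^{-10})$, and the region
$-R^2<y<2R$ contributes $O(R^{-3}\cD)$. Since $Y$, $Y'$ and $\Lambda Y$ are bounded
and $\int\varphi\lesssim R$, the second term is $O(s^{-1}R^{-4}R^{1/2}\cD^{1/2})$.
Thus $G_4=O(\cR)$.

\smallskip
\noindent\emph{Proof of \eqref{dF}.} Since
$\frac4s\cF\leq\frac8sp+\frac4s\cD\leq\frac8sp+4\cR$, the above estimates give
\[
\cF_s+\frac4s\,\cF\leq-\frac\mu{2R}\cD+C\cR .
\]
For $s_0$ large, the right-hand side is at most $Cs^{-2}R^{-1}$ by Young's inequality.

\smallskip
\noindent\emph{Proof of \eqref{lowF}.} By the Cauchy-Schwarz inequality,
$\int\eta^2\varphi=\int\e^2\varphi+O(s^{-1}R^{1/2}\cN^{1/2}+s^{-2}R)$. Together
with~\eqref{BS} and~\eqref{p}, this gives
\begin{equation}\label{low1}
\cF\geq\cN-5\int Q^4\e^2-6\alpha^4\cN-Cs^{-1}R^{-1}.
\end{equation}
Let $\zeta=\max(0,1-|y|/R)$ and $\cN_0=\int(\e_y^2+\e^2)\zeta^2$. Since
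$\zeta^2\leq\min(1,\varphi)$, we have $\cN_0\leq\cN$. Since
$|\zeta_y|\lesssim R^{-1}\sqrt\varphi$ and $|1-\zeta|\leq|y|/R$,
\[
\|\zeta\e\|_{H^1}^2=\cN_0+O(R^{-1}\cN),\qquad
\int Q^4(\zeta\e)^2=\int Q^4\e^2+O(R^{-1}\cN),
\]
and the scalar products of $\zeta\e$ with $Q$, $\Lambda Q$ and $y\Lambda Q$ are
$O(|p|+R^{-1}\cN^{1/2})$. Lemma~\ref{le:coer} for $\cL$, \eqref{BS} and~\eqref{p} yield
\[
\cN_0-5\int Q^4\e^2\geq\mu\cN_0-Cs^{-1}R^{-1}.
\]
We add the inequality $\cN-\cN_0\geq\mu(\cN-\cN_0)$ and insert the result
in~\eqref{low1}. As $6\alpha^4\leq\mu/2$, we obtain~\eqref{lowF}.
\end{proof}

\subsection{Closing the bootstrap}\label{S:close}
By~\eqref{init}, $\cF(s_0)\leq Cs_0^{-2}R_0\leq Cs_0^{-1}R_0^{-1}$. By~\eqref{dF},
$(s^4\cF)_s\leq Cs^{15/8}$. Integrating, we find $\cF\leq Cs^{-1}R^{-1}$, and
then~\eqref{lowF} gives
\begin{equation}\label{N}
\cN\lesssim s^{-1}R^{-1}.
\end{equation}
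For $s_0$ large, \eqref{flux} and~\eqref{N} strictly improve both estimates
in~\eqref{BS}.

Suppose that $s^\star<\infty$. Then $s^\star$ corresponds to a finite time $t^\star$,
and $u$ is bounded in $H^1$ on $[0,t^\star)$, so that $t^\star<T$. By~\eqref{rough},
$\lambda$ and $\sigma$ have limits at $t^\star$, with $\lambda(t^\star)>0$, and
$\|\e(t^\star)\|_{H^1}<3\alpha_0$. The decomposition and the estimates~\eqref{BS}
therefore persist beyond $s^\star$, a contradiction. This proves
Proposition~\ref{pr:BS}.

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Take $\alpha<\min(\alpha_0,\delta/3)$, $s_0$ large and $u_0\in\cO_\star$. By
Proposition~\ref{pr:BS}, all the above estimates hold on $[s_0,\infty)$. In
particular, $\|\e\|_{L^2}\leq\delta$ and $\|\e_y\|_{L^2}\to0$ as $s\to\infty$.
By~\eqref{a}, $a$ has a limit $a_\infty<0$, and~\eqref{law} shows that
\[
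\lambda\sim\ell_0^2s^{-2}\quad\mbox{as $s\to\infty$},\qquad\mbox{where }
\ell_0=\kappa/|a_\infty| .
\]
The integral $\int_{s_0}^\infty\lambda^3ds$ is finite, and
$\|u_x\|_{L^2}\sim\lambda^{-1}\|Q'\|_{L^2}\to\infty$. Hence this integral is the
maximal time $T$, and
\[
T-t=\int_s^\infty\lambda^3\sim\frac{\ell_0^6}{5s^5},\qquad
\lambda\sim\ell\,(T-t)^{\frac25},\qquad\mbox{where }\ell=(5/\ell_0)^{\frac25}.
\]
Next, $\sigma_t=(1+\gamma)\lambda^{-2}\sim\ell^{-2}(T-t)^{-4/5}$ is integrable. So
$\sigma$ has a finite limit $x_\star$, and
$x_\star-\sigma\sim5\ell^{-2}(T-t)^{1/5}$.

These conclusions are invariant by scaling, up to a change of $T$, $\ell$ and
$x_\star$. The map $u_0\mapsto s_0^{-1}u_0(s_0^{-2}\,\cdot)$ sends $\cO_\star$ to an
open set containing $Q+\e_\star$, and $\|\e_\star\|_{H^1}<\delta$. We define $\cO$ as
the intersection of this set with the open ball of center $Q$ and radius $\delta$.
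\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
Let $u$ be a solution given by Theorem~\ref{th:2} with $\delta/2$ in place of $\delta$.
Replacing $u$ by $k^{1/2}u(k^3t,kx+x_\star)$ changes $\ell$ into $k^{1/5}\ell$ and
moves the blow-up point to $0$. With $k=\ell^{-5}$, we may thus assume that
$\sigma(t)\to0$ and
\[
\theta(t):=\frac{\lambda(t)}{(T-t)^{\frac25}}\to1\quad\mbox{as $t\uparrow T$}.
\]
The function $r$ of Theorem~\ref{th:1} is then given by
\[
\lambda^{\frac12}r(t,\lambda y+\sigma)=\e(t,y)+Q(y)-\theta^{\frac12}Q(\theta y).
\]
Since $\theta^{1/2}Q(\theta\,\cdot)\to Q$ in $H^1$, we have as $t\uparrow T$
\[
\|r(t)\|_{L^2}\leq\frac\delta2+o(1),\qquad
(T-t)^{\frac25}\|\partial_xr(t)\|_{L^2}\leq\theta^{-1}\|\e_y(t)\|_{L^2}+o(1)\to0 .
\]
Moving the origin of time close enough to $T$, we obtain
$\sup_t\|r(t)\|_{L^2}\leq\delta$. The limit of $(T-t)^{2/5}\|\partial_xu(t)\|_{L^2}$
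follows from the triangle inequality.
\end{proof}

\end{document}
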